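\documentclass[11pt]{article}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}

\title{Hamiltonicity of expanders: any spectral gap, directed graphs\\ and the optimal expansion factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every $(n,d,\lambda)$-graph with $\lambda\le(1-\eps)d$ and $d\ge C\eps^{-5}\log^2(1/\eps)$ is Hamiltonian. This proves a folklore conjecture, previously known when $d$ is at least polylogarithmic in $n$. We also determine exactly which $n$-vertex graphs with an edge between any two disjoint sets of $n/C$ vertices are Hamiltonian. In particular, it is enough that smaller sets expand by a factor of $3/2$, and this factor is optimal. The spectral theorem and the exact criterion both hold for directed graphs. These results strengthen the theorems of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov on Hamilton cycles in expanders.
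\end{abstract}

\section{Introduction}

A graph is Hamiltonian if it has a cycle through all of its vertices. The classical sufficient conditions for this property concern dense graphs. For sparse graphs, expansion has been the main source of Hamilton cycles since the work of P\'osa~\cite{Posa} on random graphs, and it is natural to ask how much expansion forces a Hamilton cycle in the absence of any randomness.

Expansion is often measured by eigenvalues. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose eigenvalues, apart from the first, are at most $\lambda$ in absolute value. Krivelevich and Sudakov~\cite{KS} conjectured in 2003 that such a graph is Hamiltonian once $d/\lambda$ exceeds a large constant. For a combinatorial version, call an $n$-vertex graph, $n\ge3$, a \emph{$C$-expander} if $|N(X)|\ge C|X|$ whenever $|X|<n/2C$, and any two disjoint sets of size at least $n/2C$ are joined by an edge. Following progress in~\cite{KS,HKS,GMS} (see also~\cite{FHMV}), Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov settled the conjecture in the following form.

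\begin{thm}[\cite{DMMPS}]\label{thm:old}
If $C$ is large enough, then all $C$-expanders are Hamiltonian. Consequently, so are all $(n,d,\lambda)$-graphs for which $d/\lambda$ is large enough.
\end{thm}

This result needs very strong expansion. It has been expected that, for regular graphs, any fixed spectral gap should do. The following folklore conjecture is recorded in~\cite{Muy}.

\begin{conj}\label{conj:gap}
For each $\eps>0$ there is $d_0$ such that every $(n,d,\lambda)$-graph with $d\ge d_0$ and $\lambda\le(1-\eps)d$ is Hamiltonian.
\end{conj}

Brada\v c and Janzer~\cite{BJ} obtained the conclusion for large $n$ when $d\ge(\eps^{-1}\log n)^{10^9}$, and M\"uyesser~\cite{Muy} relaxed this to $d\ge C\eps^{-6}\log^3n$. We remove the dependence on $n$, and so prove Conjecture~\ref{conj:gap}. The dependence on $\eps$ also improves, and the edges may be directed. An \emph{$(n,d,\lambda)$-digraph} has $n$ vertices, all in- and out-degrees equal to $d$, and an adjacency matrix whose second singular value is at most $\lambda$. We regard a graph as a digraph by taking each edge in both directions.

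\begin{thm}\label{thm:gap}
There is a constant $C$ such that, if $0<\eps\le1/2$ and $d\ge C\eps^{-5}\log^2(1/\eps)$, then every $(n,d,\lambda)$-digraph with $\lambda\le(1-\eps)d$ has a directed Hamilton cycle.
\end{thm}

Thus a gap $d-\lambda\ge C'd^{4/5}(\log d)^{2/5}$ suffices, for some constant $C'$ and all $d\ge2$.

Our second result concerns the combinatorial part of Theorem~\ref{thm:old}. A digraph is \emph{$k$-joined} if it has an edge from $X$ to $Y$ for all disjoint sets $X,Y$ of $k$ vertices. We show that in such a digraph every obstruction to Hamiltonicity involves only a small set of vertices.

\begin{thm}\label{thm:local}
There is a constant $C$ such that, for every $k$-joined digraph $D$ on $n\ge Ck$ vertices, the following are equivalent.
\begin{enumerate}[label=(\roman*),nosep]
\item $D$ has a directed Hamilton cycle.
\item For all $X,Y\subseteq V(D)$ with $|X|,|Y|<k$, some union of disjoint directed paths has an edge leaving each vertex of $X$ and an edge entering each vertex of $Y$.
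\end{enumerate}
\end{thm}

From this we find the best possible expansion factor in Theorem~\ref{thm:old}, as well as a directed version.

\begin{thm}\label{thm:factor}
There is a constant $C$ such that the following hold for $n\ge Ck$.
\begin{enumerate}[label=(\alph*),nosep]
\item Every $n$-vertex $k$-joined graph with $|N(X)|\ge\frac32|X|$ for all $|X|<k$ is Hamiltonian.
\item Every $n$-vertex $k$-joined digraph with $|N^+(X)|,|N^-(X)|\ge2|X|$ for all $|X|<k$ is Hamiltonian.
\end{enumerate}
Part (a) is false, for every $C$, if $3/2$ is replaced by a smaller number.
\end{thm}

Taking $k=\lceil n/2C\rceil$ recovers Theorem~\ref{thm:old}. Our proofs use neither that theorem nor P\'osa rotations. They rest on a single construction, which is outlined in Section~\ref{sec:outline}.

\subsection{Applications}

\noindent\textbf{Random Cayley graphs.} Theorem~\ref{thm:old} and the Alon--Roichman theorem~\cite{AR} show that $C\log n$ random elements of a group of order $n$ typically give a Hamiltonian Cayley graph~\cite{DMMPS}. We obtain the optimal constant, since $\mathbb Z_2^r$ has no generating set with fewer than $r$ elements.

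\begin{thm}
Fix $\beta>0$. If $S$ is a uniformly random set of $d\ge(1+\beta)\log_2n$ elements in a group of order $n$, then the Cayley digraph of $S$ is Hamiltonian with probability $1-o(1)$ as $n\to\infty$.
\end{thm}
\begin{proof}
We may take $d=\lceil(1+\beta)\log_2n\rceil$ and sample the elements independently, as with high probability they are distinct and non-trivial. The eigenvalue estimate is a known one (compare~\cite{CM}). Let $\Pi_i$ be the permutation matrix of the $i$th element, restricted to $\mathbf 1^\perp$, and let $Y_i=\left(\begin{smallmatrix}0&\Pi_i\\ \Pi_i^T&0\end{smallmatrix}\right)$. Since $Y_i^2=I$ and $\mathbb EY_i=0$, we have $\mathbb Ee^{tY_i}=(\cosh t)I$. The Golden--Thompson inequality $\operatorname{tr}e^{A+B}\le\operatorname{tr}e^Ae^B$ gives $\mathbb E\operatorname{tr}e^{t\sum Y_i}\le2n\cosh^dt$. So the second singular value exceeds $(1-\eps)d$ with probability at most $2n2^{-d}\big((1+e^{-2t})e^{\eps t}\big)^d$. This is $o(1)$ if $t$ is large and then $\eps$ is small in terms of $\beta$. Now apply Theorem~\ref{thm:gap}.
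\end{proof}

\noindent\textbf{Bipartite expanders.} Brada\v c and Janzer~\cite{BJ} also treated bipartite graphs of polylogarithmic degree. Because Theorem~\ref{thm:gap} allows directions, it covers this case too.

\begin{thm}
There is a constant $C$ such that, if $0<\eps\le1/2$ and $d\ge C\eps^{-5}\log^2(1/\eps)$, then every $d$-regular bipartite graph with second largest eigenvalue at most $(1-\eps)d$ is Hamiltonian.
\end{thm}
\begin{proof}
Using a perfect matching, write the biadjacency matrix as $I+A$. Then $A$ is the adjacency matrix of a $(d-1)$-regular digraph with second singular value at most $(1-\eps)d+1\le(1-\eps/2)(d-1)$. A directed Hamilton cycle of this digraph, together with the matching, is a Hamilton cycle of the graph.
\end{proof}

\section{Preliminaries}

\subsection{Notation}
Digraphs have no loops or repeated edges. Their paths and cycles are directed, and disjoint means vertex-disjoint. A \emph{linear forest} is a union of disjoint paths. An edge $e$ goes from its \emph{tail} $e^-$ to its \emph{head} $e^+$. We write $\Gamma^+(X)$ and $\Gamma^-(X)$ for the sets of out- and in-neighbours of vertices of $X$, and $N^\pm(X)=\Gamma^\pm(X)\setminus X$. A \emph{perfect matching from $X$ to $Y$} is a bijection $f:X\to Y$ such that each $xf(x)$ is an edge; here $X$ and $Y$ may overlap. The \emph{$\ell$-subdivision} of a digraph replaces each edge by a path of length $\ell$. Logarithms are natural unless a base is shown, and implied constants are absolute.

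We use Chernoff's bound in the following form. If $Z$ is a sum of independent variables with values in $[0,b]$, $\mathbb EZ=\mu\le\mu'$ and $0<\delta\le1$, then
\[
\mathbb P(Z\le(1-\delta)\mu)\le e^{-\delta^2\mu/2b},\qquad \mathbb P(|Z-\mu|\ge\delta\mu')\le2e^{-\delta^2\mu'/3b}.
\]
We also use the local lemma~\cite{AS}: finitely many events determined by independent variables can all be avoided if they have weights $x_E\in(0,1)$ with $\mathbb P(E)\le x_E\prod(1-x_{E'})$, the product being over the other events which share a variable with $E$.

\subsection{Proof outline}\label{sec:outline}
It is fairly easy to cover an expander by $m=\delta n$ disjoint paths, where $\delta$ is a small constant. We wish to reserve a structure which joins any such paths into one Hamilton cycle, however their ends are paired. This role is played by the sorting networks of~\cite{HMMP,DMMPS}, and by the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy (see~\cite[Section~4]{Muy}). Those structures use a separate cycle for each elementary switch, so in a graph of logarithmic girth they can handle only $O(n/\log n)$ paths. Our main new ingredient is a structure which handles linearly many.

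Fix a set $M$ of disjoint edges of a digraph $D$, called \emph{links}. Let $D_M$ be the digraph on $M$ in which $ef$ is an edge if $e\ne f$ and $e^-f^+\in E(D)$. A path in $D_M$ describes a way to exchange links for other edges without uncovering any vertex. The danger is that the exchange closes a cycle too early. To control this, we find an acyclic network in $D_M$, and then thread its links onto one cycle of $D$ in the order of the network. The network merges a quarter of the paths, moves the remaining ends to a smaller set, and repeats. This recursion is modelled on the superconcentrators of Valiant and Pippenger~\cite{Val,Pip}. A level which handles $r$ paths costs about $\sqrt{rn}\log(n/r)$ vertices, so the total cost is a small fraction of $n$.

This is enough for Theorem~\ref{thm:local}. A digraph with a small spectral gap need not be joined, but random walks provide subdivisions of joined digraphs, in which we carry out the same construction. We then cover the other vertices by perfect matchings between random sets. Random walks and matchings of this kind also appear in~\cite{BJ,FHMV,Muy}. To avoid a loss of $\log n$, we obtain the matchings from the local lemma.

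\subsection{Expansion and connections}
A \emph{signed vertex} is a pair $(v,+)$ or $(v,-)$, and its neighbours are the out- or in-neighbours of $v$ respectively. For a set $X$ of signed vertices, $\Gamma(X)$ is the set of all their neighbours. In an $n$-vertex $k$-joined digraph,
\begin{equation}\label{eq:big}
|\Gamma(X)|>n-2k\quad\text{if $X$ has $k$ elements of the same sign.}
\end{equation}

\begin{defn}
A digraph is \emph{$k$-rich} if it is $k$-joined, has at least $100k$ vertices, and satisfies $|\Gamma(X)|\ge3|X|$ for every set $X$ of at most $2k$ signed vertices.
\end{defn}

The next two lemmas use the standard device of removing a maximal set which does not expand.

\begin{lem}\label{lem:clean}
Let $D$ be $k$-joined with $n\ge200k$ vertices. There are sets $B^+,B^-$, each of size less than $k$, with the following property, where $W=B^+\cup B^-\cup\Gamma^+(B^+)\cup\Gamma^-(B^-)$. Every set $X$ of at most $2k$ signed vertices which avoids $B=(B^+\times\{+\})\cup(B^-\times\{-\})$ has $|\Gamma(X)\setminus W|\ge3|X|$. In particular, $D-(B^+\cup B^-)$ is $k$-rich.
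\end{lem}
\begin{proof}
Write $W=W(B)$, and take $B$ maximal subject to $|B^\pm|<k$ and $|W(B)|\le4|B|$. If $X$ violates the conclusion, then $|W(B\cup X)|\le4|B\cup X|\le16k$. By~\eqref{eq:big}, $B\cup X$ has fewer than $k$ elements of each sign, contradicting maximality.
\end{proof}

\begin{lem}\label{lem:bip}
Suppose that any $k$ vertices in one class $U$ of a bipartite graph have together at least $k+t$ neighbours. Then there is $B\subseteq U$ with $|B|<k$ such that any set of at most $t$ vertices of $U\setminus B$ is covered by a matching.
\end{lem}
\begin{proof}
Take $B$ maximal subject to $|N(B)|\le|B|<k$. If $X\subseteq U\setminus B$ has $|N(X)|<|X|\le t$, then $|N(B\cup X)|<|B\cup X|<k+t$. Hence $|B\cup X|<k$, a contradiction. Now use Hall's theorem.
\end{proof}

We next need the extension and roll-back method of Friedman and Pippenger~\cite{FP} and Feldman, Friedman and Pippenger~\cite{FFP} (see also~\cite{DKN}). We include a proof of the version we use. An \emph{allocation} is a set of pairs $(x,y)$, where $x$ is a signed vertex and $y\in\Gamma(x)$, in which each $y$ occurs at most once and each $x$ at most three times. The vertices $y$ which occur are \emph{taken}, and the number of occurrences of $x$ is its \emph{load}. The allocation is \emph{good} if, whenever $|X|\le2k$,
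\[
\sigma(X):=|\{y\in\Gamma(X):y\text{ is not taken}\}|-\sum_{x\in X}(3-\operatorname{load}(x))\ge0.
\]

\begin{lem}\label{lem:online}
In an $n$-vertex $k$-rich digraph, the empty allocation is good, and deleting a pair preserves goodness. If a good allocation has fewer than $n/2$ pairs and $x$ has load less than $3$, then some pair $(x,y)$ can be added so that it stays good.
\end{lem}
\begin{proof}
The first two statements are immediate. Call $X$ \emph{tight} if $|X|\le2k$ and $\sigma(X)=0$. The function $\sigma$ is submodular, and~\eqref{eq:big} gives $\sigma(X)\ge n/2-14k>0$ for $2k\le|X|\le4k$. So a union of tight sets is tight and has size less than $2k$. Let $X^*$ be the union of the tight sets not containing $x$. As $\sigma(X^*\cup\{x\})\ge0$, some $y\in\Gamma(x)\setminus\Gamma(X^*)$ is not taken. Adding $(x,y)$ changes $\sigma(X)$ only if $x\notin X$ and $y\in\Gamma(X)$. Such a set is not tight, and $\sigma(X)$ drops by one.
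\end{proof}

A \emph{double tree of depth $t$} consists of a root and four complete binary trees of depth $t$, each attached to the root by an edge. Two of them, the \emph{out-branches}, are directed away from the root, and the two \emph{in-branches} are directed towards it. By adding a pair at an arbitrary $(v,-)$ and then growing from the taken vertex one leaf at a time, we get the following.

\begin{cor}\label{cor:grow}
An $n$-vertex $k$-rich digraph contains every double tree with at most $n/2$ vertices. For each $t\le n/2$, it has a good allocation with all loads at most $1$ whose taken vertices form a $t$-vertex path.
\end{cor}

We now show how to visit many prescribed pairs in a roughly prescribed order. Put $\varphi_n(x)=x\log(en/x)$. On $(0,n]$ this function is increasing, and $x\le\varphi_n(x)\le2\sqrt{xn}$.

\begin{lem}\label{lem:thread}
Consider a good allocation in an $n$-vertex $k$-rich digraph, with at most $n/8$ pairs and all loads at most $1$. Suppose that some disjoint ordered pairs of distinct taken vertices are divided into non-empty classes $\Lambda_1,\dots,\Lambda_q$ with $\sum_i\varphi_n(|\Lambda_i|)\le n/12$. Then these pairs can be listed as $(u_1,w_1),\dots,(u_b,w_b)$, class by class in the given order, so that the following hold.
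\begin{enumerate}[label=(\alph*),nosep]
\item There are disjoint paths from $w_i$ to $u_{i+1}$, $i\in\mathbb Z_b$, with no taken vertex in their interiors.
\item Every set $X$ of at most $2k$ signed vertices off these paths has at least $2|X|$ neighbours which are neither taken nor on the paths.
\end{enumerate}
\end{lem}
\begin{proof}
Call a sequence of pairs which have already been connected a \emph{chain}. While some class consists of $a\ge2$ chains, pick two disjoint groups of $\lfloor a/2\rfloor$ of them. Let $t\ge0$ be least with $\lfloor a/2\rfloor2^t\ge k$, so that $t\le\log_2(n/a)$. By Lemma~\ref{lem:online}, grow binary out-trees of depth $t$ from the last vertices of the chains in one group, and binary in-trees of depth $t$ from the first vertices of those in the other. This takes at most $8k$ new vertices. There is an edge from a leaf of an out-tree to a leaf of an in-tree, and it gives a path with $2t$ interior vertices which connects two chains. Delete the new allocation pairs which do not correspond to edges of this path.

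Once each class is a single chain, connect it to the next class, cyclically, in the same way with groups of size one. Each such path has at most $2\log_2n$ interior vertices. In total, the number of interior vertices is at most
\[
\sum_i\sum_{a=1}^{|\Lambda_i|}2\log_2(n/a)\le3\sum_i\varphi_n(|\Lambda_i|)\le n/4.
\]
So the allocation always has at most $n/8+n/4+8k<n/2$ pairs. Trees are only extended at signed vertices which still have their original load, so no load exceeds $3$. This proves (a). The final allocation is good and has loads at most $1$ off the paths, which gives (b).
\end{proof}

\section{Merging networks}\label{sec:networks}
In this section we define our networks, show that they merge paths into a Hamilton cycle, and then find them in joined digraphs.

\subsection{Definition and the merging lemma}
For $m\ge2$, put $r_0=m$ and $r_{j+1}=\lfloor3r_j/4\rfloor$, stopping at $r_J=1$. Note that $r_j\le2r_{j+1}$.

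\begin{defn}
An \emph{$m$-network} is a digraph whose vertices are partitioned into a sequence of \emph{layers}, with every edge going from an earlier layer to a later one. The layers are grouped into consecutive \emph{blocks}
\[
T_0,\ L_0,\ A_0,\ L_1,\ A_1,\ \dots,\ L_{J-1},\ A_{J-1},\ L_J,\ B_{J-1},\ \dots,\ B_0,\ S_0 .
\]
Here $T_0$ and $S_0$ are single layers of size $m$, and all other layers and their vertices are called \emph{inner}. Writing $T_{j+1}$ for the last layer of $A_j$ and $S_{j+1}$ for the first layer of $B_j$, we require the following for $j<J$.
\begin{enumerate}[label=(N\arabic*)]
\item For all $X\subseteq T_j$ and $Y\subseteq S_j$ of size $\lfloor r_j/2\rfloor$, there are $r_j-r_{j+1}$ disjoint paths from $X$ to $Y$ with non-empty interiors in $L_j$.
\item Any $r_{j+1}$ vertices of $T_j$ are the first vertices of disjoint paths to $T_{j+1}$ which otherwise lie in $A_j$. Any $r_{j+1}$ vertices of $S_j$ are the last vertices of disjoint paths from $S_{j+1}$ which otherwise lie in $B_j$.
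\item For all $x\in T_J$ and $y\in S_J$, there are paths of both odd and even length from $x$ to $y$ with non-empty interiors in $L_J$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:merge}
Let $M$ be a set of disjoint edges in a digraph $D$, and let $N\subseteq D_M$ be an $m$-network. Let $Q$ be a cycle in $D$ which traverses all inner links of $N$, layer by layer in order. Suppose that $D-V(Q)$ is covered by $m$ disjoint paths from the heads of the links in $S_0$ to the tails of the links in $T_0$. Then $D$ is Hamiltonian.
\end{lem}
\begin{proof}
Let $v_1,\dots,v_b$ be the inner links in their order on $Q$. Choose an edge $e_*$ of $Q$ between the last link of $L_J$ and the next link. Deleting $e_*,v_1,\dots,v_b$ breaks $Q$ into paths, which we call \emph{segments}.

We grow a linear forest $F$, beginning with the $m$ given paths and the segment from $v_b^+$ to $v_1^-$. At all times, one path of $F$ ends at a vertex called the \emph{front}, and every other path ends at the tail of a link carrying a \emph{token}. Likewise, one path starts at the \emph{back}, and every other path starts at the head of a link carrying a \emph{hole}. Initially the front is $v_1^-$, the back is $v_b^+$, the tokens are on $T_0$ and the holes are on $S_0$. We use three operations.

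In a \emph{forward step}, the front is the tail of a link $v$, and we append the segment starting at $v^+$ to a path of $F$. We attach it either by the edge $v$ itself, or by an edge $e^-v^+$, where $e$ carries a token and $ev\in E(N)$. In the second case the token \emph{moves} from $e$ to $v$. In both cases the end of the segment becomes the front. As edges of $N$ go to later layers, by sweeping the front through a block we can move tokens along any disjoint paths which continue in that block.

A \emph{backward step} is symmetric. If the back is $v^+$, we prepend the segment ending at $v^-$, using either $v$ or an edge $v^-f^+$, where $f$ carries a hole and $vf\in E(N)$. In the second case the hole moves to $v$. Neither kind of step creates a cycle, since the added segment is new.

Finally, suppose that $e$ carries a token, $f$ carries a hole, $ef\in E(N)$, and $e^-,f^+$ lie on different paths. Then we may \emph{join} these paths by $e^-f^+$, and remove the token and the hole.

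Suppose that $j<J$, that there are $r_j$ tokens on $T_j$ and $r_j$ holes on $S_j$, and that the front and back are about to enter $L_j$ and $B_j$. Of the $r_j+1$ paths in $F$, at least $r_j-1\ge\lfloor r_j/2\rfloor$ start at a hole and end at a token. Colour $\lfloor r_j/2\rfloor$ of these blue, and colour all other paths red. Apply (N1) to $\lfloor r_j/2\rfloor$ of the tokens of red paths and to the holes of the blue paths. Sweep the front through $L_j$, moving $r_j-r_{j+1}$ tokens to the penultimate vertices of the paths given by (N1). Every step extends a red path, so the front and the moving tokens remain at ends of red paths. Therefore the last edge of each path from (N1) leads from the end of a red path to the start of a blue one. These edges create no cycle, and we perform all the corresponding joins.

There remain $r_{j+1}$ tokens on $T_j$ and $r_{j+1}$ holes on $S_j$. Using (N2), sweep the front through $A_j$ and the back through $B_j$ to move them to $T_{j+1}$ and $S_{j+1}$.

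Eventually there is one token, on $T_J$, and one hole, on $S_J$, and $F$ has two paths. One ends at the token and the other at the front, and these roles are exchanged exactly when the token moves. By (N3), we can choose the parity of the number of moves in $L_J$ so that, after the last sweep, the token and the hole belong to different paths. Joining them gives a Hamilton path from $e_*^+$ to $e_*^-$, which $e_*$ closes into a cycle.
\end{proof}

For Theorem~\ref{thm:gap} we will need to subdivide networks.

\begin{obs}\label{obs:sub}
Let $N$ be an $m$-network with in- and out-degrees at most $\Delta$, and let $\ell$ be odd. The $\ell$-subdivision of $N$ contains an $m$-network in which each layer $\Lambda$ of $N$ is replaced by at most $2\ell$ layers, each of size at most $\Delta|\Lambda|$.
\end{obs}
\begin{proof}
Discard the edges not used in (N1)--(N3). Assign an edge to its head if the head is in $L_J$ or an earlier block, and to its tail otherwise. For each layer $\Lambda$, put the vertices subdividing the edges assigned to heads in $\Lambda$ into $\ell-1$ new layers just before $\Lambda$. Put those for the edges assigned to tails in $\Lambda$ into $\ell-1$ new layers just after $\Lambda$. The new layers belong to the block of $\Lambda$. The paths in (N1)--(N3) then stay in the required blocks, and their lengths keep their parities.
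\end{proof}

\subsection{Finding networks}

\begin{lem}\label{lem:network}
There is an absolute constant $0<\gamma\le2^{-18}$ such that, if $k\le\gamma h$ and $2\le m\le\gamma h$, then every $k$-joined digraph on $h$ vertices contains an $m$-network whose layers satisfy $\sum_\Lambda\sqrt{|\Lambda|}\le\sqrt h$.
\end{lem}
\begin{proof}
Put $k_j=\lceil r_j/8\rceil$, and define the integer $t_j$ by $h/2^{10}<r_j2^{t_j}\le h/2^9$. \emph{Level $j$} will consist of $8r_j$ disjoint double trees of depth $t_j$, with their roots divided into sets $T_j,S_j$ of size $4r_j$. It has at most $h/8$ vertices, and any $k_j$ of its branches have more than $h/2^{13}$ leaves. For $j<J$, we pair up families of branches as follows.
\begin{center}
\begin{tabular}{c|l|l}
block & out-branches & in-branches\\\hline
$L_j$ & the first at each root in $T_j$ & the first at each root in $S_j$\\
$A_j$ & the second at each root in $T_j$ & one at each root in $T_{j+1}$\\
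$B_j$ & one at each root in $S_{j+1}$ & the second at each root in $S_j$
\end{tabular}
\end{center}

The levels are too large to coexist, so we thin them. Consider one row, with out-branches from level $i$ and in-branches from level $i'$. As the digraph is $k$-joined, there are at least $h/2^{14}$ disjoint edges from the leaves of any $k_i$ of these out-branches to the leaves of any $k_{i'}$ of these in-branches. Keep each leaf independently with probability $q=2^9\sqrt{r_j/h}\le1$. The probability that, for some choice of branches, none of these edges keeps both ends is at most $2^{8r_j}e^{-16r_j}<1/2$. With probability at least $1/2$, at most $2qh$ leaves are kept. Fix an outcome which is favourable in both respects. In these branches, retain only the paths between the roots and the kept leaves. Retain also the edges from kept leaves of the out-branches to kept leaves of the in-branches.

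For $L_J$, use one out-branch at each of the four roots in $T_J$ and one in-branch at each root in $S_J$. Each has at least $k$ leaves and at least $k$ parents of leaves. For each of the $16$ pairs of branches, choose an edge from a leaf to a leaf, and an edge from a parent of a leaf to a leaf. Retain only these edges and the paths between their ends and the roots. This gives (N3). Branches with no role in any block are discarded.

The layers are the sets $T_j,S_j$ and the non-empty sets of retained vertices at a given depth in a given family. They can be ordered within the blocks so that all edges go forwards. Level $j$ contributes $O(\log(h/r_j))$ layers, each of size $O(\sqrt{r_jh})$. Since $r_j\le(3/4)^j\gamma h$, for small $\gamma$ we have
\[
\sum_\Lambda\sqrt{|\Lambda|}=O\Big(\sqrt h\sum_j(r_j/h)^{1/4}\log(h/r_j)\Big)\le\sqrt h/2 .
\]
In particular, at most $h/4$ vertices are retained. We can therefore build the levels one after another, thinning each row as soon as both of its families exist. At most two levels are then not fully thinned, so at least $h/2$ vertices are always unused. Lemma~\ref{lem:clean} and Corollary~\ref{cor:grow} find each new double tree among them.

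Call two roots \emph{adjacent} in a row if there is a retained edge between their branches. A matching between roots gives disjoint paths through the block of that row. For $X,Y$ as in (N1), a maximal matching has size at least $\lfloor r_j/2\rfloor-k_j+1$. This is at least $\lceil r_j/4\rceil=r_j-r_{j+1}$, because $\lfloor r/2\rfloor-\lceil r/4\rceil+1\ge(r-1)/4\ge r/8$ for $r\ge2$. So (N1) holds.

To obtain (N2), for $j=J-1,\dots,0$ in turn we delete fewer than $k_j$ roots from $T_j$. Any $k_j$ roots of $T_j$ are together adjacent to at least $4r_{j+1}-2k_{j+1}\ge2r_{j+1}\ge k_j+r_{j+1}$ of the remaining roots of $T_{j+1}$. By Lemma~\ref{lem:bip}, after such a deletion any $r_{j+1}$ roots of $T_j$ can be matched into $T_{j+1}$. Treat the sets $S_j$ in the same way, and finally shrink $T_0$ and $S_0$ to size $m$. The deletions preserve (N1) and (N3).
\end{proof}

The constant $\gamma$ is fixed from now on.

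\section{Proofs of Theorems~\ref{thm:local} and~\ref{thm:factor}}
We first find the paths required by Lemma~\ref{lem:merge}.

\begin{lem}\label{lem:cover}
Let $D$ be $k$-joined, with vertex partition $S\cup W\cup T$ where $|S|=|T|=3k$. Suppose that $|\Gamma(X)\cap W|\ge2|X|$ for every set $X$ of at most $2k$ signed vertices. Then $D$ is covered by $3k$ disjoint paths from $S$ to $T$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:bip}, there is $B^+\subseteq S\cup W$ with $|B^+|<k$ such that any set of at most $k$ other vertices of $S\cup W$ can be matched to out-neighbours in $T$. Define $B^-\subseteq W\cup T$ symmetrically, using in-neighbours in $S$. By Hall's theorem, we can give each vertex of $B^+$ two out-neighbours in $W$, coloured red, and each vertex of $B^-$ two in-neighbours in $W$, coloured blue, with all these neighbours distinct.

The edges to red neighbours form a digraph with in-degrees at most one, so its cycles are disjoint. For each vertex of $B^+$, we can thus select one of its two edges which lies on no such cycle. Do the same for $B^-$. A selected edge of the first kind has a red head, so it cannot be followed by one of the second kind, which has a blue tail. Hence the selected edges form no cycle. Order $V(D)$, with $S$ first and $T$ last, so that they all go forwards.

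It suffices to find a perfect matching from $S\cup W$ to $W\cup T$ consisting of forward edges. If there is none, then there are $X\subseteq S\cup W$ and $Y\subseteq W\cup T$ with $|X|+|Y|>|W|+3k$ and no forward edge from $X$ to $Y$. If $|X|\le k$, then forward edges match $X\cap B^+$ into $W$ and $X\setminus B^+$ into $T$, a contradiction. So $|X|>k$, and similarly $|Y|>k$. Let $x$ be the $k$th vertex of $X$ and $y$ the $k$th last vertex of $Y$. Since $D$ is $k$-joined, $y\le x$ in the order, which forces $x,y\in W$. But then $|X|+|Y|\le2k+|W|$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If $D$ has a Hamilton cycle, then its edges leaving $X$ or entering $Y$ form the linear forest in (ii).

Conversely, assume (ii), and take $B^+,B^-,W$ from Lemma~\ref{lem:clean}. Let $F$ be an edge-minimal linear forest as in (ii) for $X=B^+$ and $Y=B^-$. It has fewer than $2k$ edges, all inside $W$. Contract each path of $F$ to a vertex, keeping the edges into its first vertex and out of its last, and deleting loops. The result is $k$-joined. Its signed vertices correspond to signed vertices of $D$ outside $B$, and no vertex outside $W$ is contracted, so it is $k$-rich. Any Hamilton cycle of it lifts to $D$. We may therefore assume that $D$ is itself $k$-rich, with $n/k$ large.

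Let $h=\lfloor n/600\rfloor$. Take the allocation of Corollary~\ref{cor:grow} with a path on $2h$ vertices, and let $M$ be the perfect matching of this path. The digraph $D_M$ is $k$-joined, so Lemma~\ref{lem:network} gives a $3k$-network in it with $\sum_\Lambda\varphi_n(|\Lambda|)\le2\sqrt{nh}\le n/12$. Apply Lemma~\ref{lem:thread} to the pairs $(e^-,e^+)$ for the inner links $e$, with the layers as classes. We obtain a cycle $Q$ through these links, layer by layer. Let $S$ be the set of heads of $S_0$, and $T$ the set of tails of $T_0$. These vertices are taken and lie off $Q$. By Lemma~\ref{lem:thread}(b), Lemma~\ref{lem:cover} applies to $D-V(Q)$, and Lemma~\ref{lem:merge} completes the proof.
\end{proof}

To verify condition (ii) from expansion, we use the following consequence of Hall's theorem.

\begin{lem}\label{lem:slots}
Let $a,b$ be positive integers, and give each vertex of a digraph $b$ slots. Suppose that $b|N^+(X)|\ge a|X|$ for all $X\subseteq S$. Then we can order $S$ and assign $a$ slots to each $x\in S$, using no slot twice, so that each slot assigned to $x$ is owned by an out-neighbour of $x$ which is outside $S$ or later than $x$.
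\end{lem}
\begin{proof}
We use induction on $|S|$, the empty case being trivial. Let $S'$ be a maximal proper subset of $S$ with $b|\Gamma^+(S')\setminus S|\le a|S'|$. For non-empty $X\subseteq S\setminus S'$, we have $b|\Gamma^+(S'\cup X)\setminus S|\ge a|S'\cup X|$, by maximality or by the hypothesis for $S$. Hence $b|\Gamma^+(X)\setminus(S\cup\Gamma^+(S'))|\ge a|X|$. By Hall's theorem, we can serve $S\setminus S'$ with slots outside $S\cup\Gamma^+(S')$. Serve $S'$ by induction, and put it first in the order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
We check condition (ii) of Theorem~\ref{thm:local} for given $X,Y$.

For (a), sets of size between $k$ and $2k$ have at least $n-3k\ge3k$ outside neighbours. So Lemma~\ref{lem:slots} applies to $S=X\cup Y$ with $(a,b)=(3,2)$. We build a linear forest by going through $S$ in order and raising the degree of each vertex $x$ to two, using edges to owners of its three slots. When we reach $x$, each vertex not yet treated has degree at most the number of its own slots already used. Thus $x$ has degree at most two, the owners of its slots have degree at most one, and an owner of two of its slots is isolated. If $x$ has degree one, join it to an owner which is not the other end of its path. If $x$ is isolated, join it to two owners in different components. These exist, as either there are three distinct owners or one of the two owners is isolated. Finally, direct each path. Every vertex of $S$ is then both entered and left.

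For (b), apply Lemma~\ref{lem:slots} with $(a,b)=(2,1)$ to $X$, and to $Y$ in the reversed digraph. This gives disjoint pairs of out-neighbours for the vertices of $X$, and disjoint pairs of in-neighbours for those of $Y$. A union of two matchings is bipartite, so we can colour the vertices red and blue with every pair receiving both colours. Take the edge from each $x\in X$ to the red vertex in its pair, and the edge to each $y\in Y$ from the blue vertex in its pair. By the orders in Lemma~\ref{lem:slots}, neither family contains a cycle. An edge of the first family cannot be followed by one of the second, so their union is acyclic too. Each family is a matching between tails and heads. By the Mendelsohn--Dulmage theorem~\cite{MD}, the union contains one such matching which covers both the tails $X$ and the heads $Y$. This is the required linear forest.

For sharpness, fix $t$ and take a large clique containing distinct vertices $w$ and $s_i,a_i',b_i'$ for $i\le t$. Add vertices $v,a_i,b_i$ with $N(v)=\{w,s_1,\dots,s_t\}$, $N(a_i)=\{s_i,a_i'\}$ and $N(b_i)=\{s_i,b_i'\}$. The graph is $k$-joined for $k=2t+2$. A Hamilton cycle would contain every path $a_is_ib_i$, leaving only one usable edge at $v$, so there is none. Sets of size less than $k$ which meet the clique or avoid $v$ expand by a factor of at least $3/2$. Any other set $X$ has $|N(X)|=|X|+t\ge\big(1+\frac t{2t+1}\big)|X|$, and this factor tends to $3/2$.
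\end{proof}

\section{Matchings and subdivisions in spectral expanders}
In this section we prove the two further lemmas needed for Theorem~\ref{thm:gap}. Throughout, $D$ is an $(n,d,(1-\eps)d)$-digraph on a vertex set $V$, with $\eps\le1/2$ and $d\ge2$, and we put $\eta=10^{-5}\eps$. A set is \emph{$\alpha$-sparse} if every vertex has at most $\alpha d$ in-neighbours and at most $\alpha d$ out-neighbours in it. By double counting, such a set has at most $\alpha n$ vertices.

\subsection{Perfect matchings between random sets}
Call a pair $(U,W)$ of vertex sets \emph{$p$-robust} if there is a perfect matching from $U'$ to $W'$ whenever $|U'|=|W'|$ and both $U\triangle U'$ and $W\triangle W'$ are $\eta p$-sparse. Give the vertices independent, identically distributed labels $\xi_v$. A \emph{test of density $p$} is a pair $(I,I')$ of sets of labels, each of probability $p$. It \emph{succeeds} if $U=\{v:\xi_v\in I\}$ and $W=\{v:\xi_v\in I'\}$ form a $p$-robust pair.

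\begin{lem}\label{lem:sample}
There is an absolute constant $K$ with the following property. Consider between $1$ and $d^4$ tests, each with a density $p$ satisfying $\eps^2pd\ge K\log d$. For each vertex $v$, let $E_v$ be an event of probability at most $d^{-20}$ determined by the labels of its in- and out-neighbours. Then, with positive probability, all the tests succeed and no $E_v$ occurs.
\end{lem}

We encode a violation of Hall's condition by a small sample, in the spirit of Sapozhenko's container method~\cite{Sap}, and apply the local lemma over connected sets, as Bilu and Linial do in~\cite{BL}.

\begin{proof}
Let $\cB$ be the bipartite graph on the signed vertices which joins $(u,+)$ to $(v,-)$ for each edge $uv$ of $D$. It is $d$-regular with second eigenvalue at most $(1-\eps)d$. Hence, writing $\partial Z$ for the set of edges of $\cB$ with exactly one end in $Z$,
\begin{equation}\label{eq:cut}
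|\partial Z|\ge\eps d\,|Z|\,(2n-|Z|)/2n.
\end{equation}
Fix a test, and put $\bar d=pd$ and $q=1/(\eta\bar d)\le1$. Let $G$ be the subgraph of $\cB$ induced by $(U\times\{+\})\cup(W\times\{-\})$. Call the test \emph{regular at $v$} if $v$ has $(1\pm\eta)\bar d$ in-neighbours in $U$ and $(1\pm\eta)\bar d$ out-neighbours in $W$.

For $F\subseteq V(\cB)$, let $\widehat F$ be the set of vertices of $\cB$ with at least $1/(2\eta)$ neighbours in $F$. Let $\cB^5$ join the vertices at distance at most $5$ in $\cB$. Consider an integer $s$ with $\bar d/3\le s\le2pn$, and a non-empty set $F$ contained in a connected subgraph of $\cB^5$ with at most $4qs$ vertices. Let $E(s,F)$ be the event that all of the following hold.
\begin{enumerate}[label=(\arabic*),nosep]
\item $s/2\le|\widehat F\cap V(G)|\le1.1pn$.
\item Fewer than $\eps\bar ds/256$ edges of $\partial\widehat F$ lie in $G$.
\item No vertex $(v,-)$ is joined to $U\times\{+\}$ by more than $2\bar d$ edges of $\partial\widehat F$.
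\end{enumerate}

\begin{claim}\label{cl:witness}
If the test is regular at every vertex but does not succeed, then some $E(s,F)$ occurs.
\end{claim}
\begin{proof}
Let $U',W'$ witness the failure, and define $G'\subseteq\cB$ from them as above. Every vertex of $\cB$ has at most $\eta\bar d$ neighbours in $V(G)\triangle V(G')$, and so has $(1\pm2\eta)\bar d$ neighbours in $G'$. In particular, $|U'|\le(1+2\eta)pn$.

Let $X$ be a smallest set, in either class of $G'$, with $|N_{G'}(X)|<|X|$. The complement of $N_{G'}(X)$ in its class also violates Hall's condition, so $Z=X\cup N_{G'}(X)$ has size at most $|U'|$. Comparing degrees, at most $2\eta\bar d|Z|$ edges of $G'$ leave $Z$. Let $S\subseteq V(G')$ be a smallest non-empty set which is left by at most $2\eta\bar d|S|$ edges of $G'$, and put $s=|S|\le|U'|$. By minimality $G'[S]$ is connected. Its minimum degree is at least $\bar d/3$, since deleting a vertex of smaller degree would reduce the number of leaving edges by at least $(1/3-2\eta)\bar d\ge2\eta\bar d$. In particular, $s\ge\bar d/3$.

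Put each vertex of $S$ into $F$ independently with probability $q$. We bound the expected size of $S\triangle(\widehat F\cap V(G))$ in three parts.
\begin{itemize}[nosep]
\item Counting edges between $S\setminus V(G)$ and $S$ gives $|S\setminus V(G)|\le3\eta s$.
\item At most $10\eta s$ vertices of $S$ have fewer than $3\bar d/4$ neighbours in $S$, as each sends at least $\bar d/5$ edges out of $S$ in $G'$. Any other vertex of $S$ expects at least $3/(4\eta)$ neighbours in $F$. By Chebyshev's inequality, it lies outside $\widehat F$ with probability at most $12\eta$.
\item At most $3\eta\bar ds$ edges join $S$ to $V(G)\setminus S$. By Markov's inequality, the expected number of vertices of $V(G)\setminus S$ in $\widehat F$ is at most $2\eta q\cdot3\eta\bar ds=6\eta s$.
\end{itemize}
The total is at most $31\eta s$. So there is a choice with $|F|\le3qs$ and $|S\triangle(\widehat F\cap V(G))|\le100\eta s$. This gives (1), and in particular $F\ne\emptyset$. The number of edges of $\partial\widehat F$ in $G$ is at most $3\eta\bar ds+100\eta s\cdot2\bar d<\eps\bar ds/256$, which is (2). Regularity gives (3).

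Finally, take a maximal set $F_0\subseteq S$ of vertices with pairwise disjoint neighbourhoods in $G'[S]$. Then $|F_0|\le3s/\bar d\le qs$, and every vertex of $S$ is within distance $2$ of $F_0$. As $G'[S]$ is connected, $F\cup F_0$ is connected in $\cB^5$.
\end{proof}

\begin{claim}\label{cl:prob}
There is an absolute constant $c_1>0$ such that $\mathbb P(E(s,F))\le e^{-4c_1\eps s}$.
\end{claim}
\begin{proof}
Note that $\eps s\ge(K/3)\log d$ is large. The variable $|\widehat F\cap V(G)|$ has mean $p|\widehat F|$, and each label contributes at most $2$ to it. So if $|\widehat F|\le s/(4p)$ or $|\widehat F|\ge3n/2$, then (1) has probability $e^{-\Omega(s)}$.

Otherwise, $|\partial\widehat F|\ge\eps ds/(16p)$ by~\eqref{eq:cut}. View these as edges of $D$. Fix a partition $V=V_1\cup V_2$ such that at least a quarter of them go from $V_1$ to $V_2$, and consider only those edges. Reveal the labels on $V_1$. Each vertex is the tail of at most $d$ edges, so, except with probability $e^{-\eps s/512}$, at least $\eps ds/128$ of the edges have their tail in $U$. If more than $2\bar d$ of these share a head, then (3) fails. If not, reveal the labels on $V_2$. Except with probability $e^{-\eps s/2048}$, at least $\eps\bar ds/256$ of these edges also have their head in $W$, and then (2) fails.
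\end{proof}

The event $E(s,F)$ is determined by the labels within distance $2$ of $F$ in $\cB$, of which there are at most $sd^3$. In a graph of maximum degree $\Delta$, a vertex lies in at most $(e\Delta)^t$ connected sets of size $t$. Hence, for a given test and a given $s$, each label is involved in at most $d^{3+30qs}\le d^{31qs}\le e^{c_1\eps s}$ of these events. Here we used $qs\ge1/(3\eta)$ and $q\log d\le10^5\eps/K$.

Enlarge $E_v$ to include the event that some test is not regular at $v$. By Chernoff's bound its probability is still at most $2d^{-20}$. Give it weight $d^{-19}$, and give $E(s,F)$ weight $e^{-2c_1\eps s}$. For large $K$, the total weight of the events involving any one label is at most
\[
2d\cdot d^{-19}+\sum_{\text{tests}}\ \sum_{s\ge\bar d/3}e^{-c_1\eps s}\le d^{-17}.
\]
For an event involving $t$ labels, the product in the local lemma is therefore at least $\exp(-2td^{-17})$. This is at least $1/2$ for $E_v$. It is at least $e^{-2c_1\eps s}$ for $E(s,F)$, because $d$ is large and $\eps\ge d^{-1/2}$. By Claim~\ref{cl:prob} the local lemma applies, and Claim~\ref{cl:witness} finishes the proof.
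\end{proof}

\subsection{Subdivisions of joined digraphs}
Let $\ell$ be the least odd integer with $\ell\ge2+\eps^{-1}\log(100/\gamma^2)$, so that $\ell=O(1/\eps)$.

\begin{lem}\label{lem:model}
There are absolute constants $\Delta$ and $c_0>0$ such that the following holds. Let $h$ be an integer such that $\alpha=h/n$ satisfies $\frac{\log d}{c_0d}\le\alpha\le c_0\eps^2$, and let $U_0\subseteq V$ have size at most $c_0\eps n$. Then each of the following is true for some $\lfloor\gamma h\rfloor$-joined digraph $H$ on $h$ vertices with in- and out-degrees at most $\Delta$.
\begin{enumerate}[label=(\alph*),nosep]
\item $D-U_0$ contains the $\ell$-subdivision of $H$ on a $\Delta\ell\alpha$-sparse vertex set, with $V(H)$ being $8\alpha$-sparse.
\item $D-U_0$ has a set $M$ of disjoint edges such that $V(M)$ is $\Delta\ell\alpha$-sparse and $D_M$ contains the $\ell$-subdivision of $H$.
\end{enumerate}
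\end{lem}
\begin{proof}
Put $\kappa=400/\gamma^2$ and $\Delta=\lceil128\kappa^2\rceil$, and let $c_0$ be small. By a \emph{neighbourhood} we mean the in- or out-neighbourhood of a vertex. Each vertex lies in $2d$ of them.

First select each edge of $D$ independently with probability $2\alpha/d$, so that we expect $2h$ edges. Discard a selected edge if it meets $U_0$, meets another selected edge, or meets a neighbourhood containing more than $8\alpha d$ ends of selected edges. A neighbourhood expects $4\alpha d$ ends, so by Chernoff's bound it exceeds this limit with probability at most $d^{-3}$, even given that one particular edge is selected. We thus expect to discard at most $4\alpha|U_0|+2h(8\alpha+4d^{-2})\le h$ edges. Hence $D-U_0$ has disjoint edges $x_1y_1,\dots,x_hy_h$ with an $8\alpha$-sparse vertex set.

For (a), redefine $y_i=x_i$, and consider walks with $t=\ell$ steps which follow edges forwards. For (b), consider walks with $t=2\ell-1$ steps which follow edges alternately forwards and backwards, starting forwards. Select each such walk from $X=\{x_i\}$ to $Y=\{y_i\}$ independently with probability $\kappa/(\alpha d^t)\le1$.

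Let $P$ be the adjacency matrix of $D$ divided by $d$, and let $P_i$ be $P$ or $P^T$ according to the direction of step $i$. For $X'\subseteq X$ and $Y'\subseteq Y$, all entries of $P^T\mathbf 1_{X'}$ and $P\mathbf 1_{Y'}$ are at most $8\alpha$, so these vectors have squared norm at most $8\alpha h$. If $|X'|=|Y'|=\lfloor\gamma h\rfloor\ge\gamma h/2$, then the expected number of selected walks from $X'$ to $Y'$ is
\[
\frac\kappa\alpha\,\mathbf 1_{X'}^TP_1\cdots P_t\mathbf 1_{Y'}\ge\frac\kappa\alpha\Big(\frac{|X'||Y'|}n-(1-\eps)^{t-2}\,8\alpha h\Big)\ge\frac{\kappa\gamma^2h}8=50h.
\]
Since $4^he^{-50h/8}<1/2$, with probability more than $1/2$ every such pair $X',Y'$ has at least $25h$ selected walks.

The matrices $P_i$ are doubly stochastic with entries at most $1/d$. It follows that we expect at most $8\kappa$ selected walks to start at a given vertex, and likewise to end there. We expect at most $(\kappa/\alpha)(8\alpha)^2=64\kappa\alpha$ to visit a given vertex at a given interior position. Now discard every selected walk of one of the following kinds, where we list a bound on the expected number of each.
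\begin{itemize}[nosep]
\item Its interior meets $U_0\cup X\cup Y$: at most $64\kappa\alpha t(|U_0|+2h)$.
\item Its interior repeats a vertex: at most $8\kappa ht^2/d$.
\item Its interior meets the interior of another selected walk: at most $n(64\kappa\alpha t)^2$.
\item Its interior meets a neighbourhood which receives more than $200\kappa\alpha td$ interior visits in total: at most $8\kappa h\cdot2td\cdot d^{-3}$, by Chernoff's bound with summands in $[0,t]$.
\item At least $\Delta$ other selected walks have the same first vertex, or at least $\Delta$ have the same last vertex: at most $8\kappa h\cdot16\kappa/\Delta\le h$, by Markov's inequality.
\end{itemize}
As $t=O(1/\eps)$ and $1/d\le\alpha\le c_0\eps^2$, the first four bounds are $O(c_0h)$. So with probability at least $1/2$ we discard at most $4h$ walks. Fix an outcome with both of the properties found.

Let $H$ have an edge $ij$, for $i\ne j$, if some walk from $x_i$ to $y_j$ remains. Then $H$ is $\lfloor\gamma h\rfloor$-joined, with degrees at most $\Delta$. The remaining walks, together with $X\cup Y$, form a set which is $(200\kappa t+8)\alpha$-sparse, and hence $\Delta\ell\alpha$-sparse. This proves (a). For (b), let $M$ consist of the edges $x_iy_i$ and the edges which the remaining walks traverse backwards. Each walk is then a path of length $\ell$ in $D_M$.
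\end{proof}

\section{Proof of Theorem~\ref{thm:gap}}
We now combine our lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Recall that $\eta=10^{-5}\eps$, and put $\zeta=\eta/100$ and $\rho=\zeta/100$. Choose a small absolute constant $c$, and then let $C$ be large. Set
\[
h=\lfloor c^2\eps^3n/\log(1/\eps)\rfloor,\qquad h'=\lfloor c\eps^2n\rfloor,\qquad m=\lfloor\gamma h\rfloor,\qquad p=m/n.
\]
The hypothesis gives $d/\log d=\Omega\big((C/\log C)\,\eps^{-5}\log(1/\eps)\big)$. Since $n>d$, both $m$ and $\eps^2pd/\log d$ are as large as we wish.

\medskip\noindent\textbf{The network.}
Apply Lemma~\ref{lem:model}(b) with $h$ and $U_0=\emptyset$ to get $H$ and $M$. Then apply Lemma~\ref{lem:model}(a) with $h'$ and $U_0=V(M)$ to get a subdivision of a digraph $H'$. Let $U$ be the union of $V(M)$ and the vertex set of this subdivision. Then $U$ is $O(c\eps)$-sparse, and $V(M)\cup V(H')$ is $O(c\eps^2)$-sparse. By Lemma~\ref{lem:clean}, $H'$ has a $\lfloor\gamma h'\rfloor$-rich subdigraph $H''$ on $h''\ge h'/2$ vertices.

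Lemma~\ref{lem:network} gives an $m$-network in $H$, with layers $\Lambda$. Observation~\ref{obs:sub} turns it into an $m$-network $N\subseteq D_M$, with layers $\Lambda'$. We have
\begin{equation}\label{eq:cost}
\sum_{\Lambda'}\varphi_{h''}(|\Lambda'|)\le2\ell\Delta\sum_\Lambda|\Lambda|\log\frac{eh'}{|\Lambda|}\le2\ell\Delta h\Big(2+\log\frac{h'}h\Big)=O\big(c^2\log(1/c)\,\eps^2n\big)\le\frac{h''}{16}.
\end{equation}

\noindent\textbf{Random sets.}
Give each vertex an independent uniform label $(\xi_v,\xi_v')\in[0,1)^2$. For $i\le4$, let $R_i=\{v:(i-1)\rho\le\xi'_v<i\rho\}$, and put $U^*=U\cup R_1\cup\dots\cup R_4$. Divide $[0,1)$ into equal \emph{cells} of length between $\zeta p/2$ and $\zeta p$; there are at most $d$ of them. An \emph{interval} is a union $I$ of consecutive cells. We write $|I|$ for its length, and $V(I)=\{v:\xi_v\in I\}$. By Lemma~\ref{lem:sample}, we can fix labels with the following properties.
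\begin{enumerate}[label=(P\arabic*),nosep]
\item Each pair $(R_i,R_i)$ is $\rho$-robust.
\item If $I,I'$ are intervals with $p/3\le|I|=|I'|\le2p$, then $(V(I),V(I'))$ is $|I|$-robust.
\item Each set $R_i\cap U$ is $(\eta\rho/2)$-sparse.
\item For each interval $I$ with $|I|\le2p$, the set $V(I)\cap U^*$ is $\zeta p$-sparse, and every vertex has $(|I|\pm\zeta p)d$ in-neighbours and $(|I|\pm\zeta p)d$ out-neighbours in $V(I)$.
\end{enumerate}
Indeed, (P1) and (P2) amount to at most $d^4$ tests. Let $E_v$ be the event that a degree condition in (P3) or (P4) fails at $v$. In the two sparseness conditions, the expected degrees are at most half the permitted ones. Chernoff's bound therefore gives $\mathbb P(E_v)\le O(d^2)e^{-\Omega(\eps^2pd)}\le d^{-20}$.

\begin{claim}\label{cl:connect}
Let $X,Y$ be disjoint sets of equal size, and let $Z$ be a set such that $X\cup Y\cup Z$ is $(\eta\rho/2)$-sparse. For each $i\le4$, there are $|X|$ disjoint paths from $X$ to $Y$ with interiors in $R_i\setminus(U\cup Z)$.
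\end{claim}
\begin{proof}
Let $R=R_i\setminus(U\cup X\cup Y\cup Z)$. By (P1) and (P3), there is a perfect matching from $X\cup R$ to $Y\cup R$. Its edges form the required paths, and possibly some cycles, which we ignore.
\end{proof}

Order $V$ by increasing $\xi_v$, breaking ties arbitrarily. A \emph{run} of a set $W$ is a set of between $\lfloor m/2\rfloor$ and $m$ consecutive elements of $W$.

\begin{claim}\label{cl:runs}
Let $V\setminus U^*\subseteq W\subseteq V$. Every run of $W$ is $2p$-sparse, and there is a perfect matching from any run of $W$ to any other of the same size.
\end{claim}
\begin{proof}
By (P4) and double counting, $|V(I)\cap W|=(|I|\pm2\zeta p)n$ for every interval with $|I|\le2p$. Let $X$ be a run of size $s$, and let $I$ be the smallest interval with $X\subseteq V(I)$. All vertices of $V(I)\cap W$ outside the two end cells belong to $X$. It follows that $|I|=s/n\pm4\zeta p$, that $X$ is $2p$-sparse, and that $V(I)\setminus X$ is $5\zeta p$-sparse. Given two runs of size $s$, shorten the longer of their intervals, by at most $8\zeta p$, to make the lengths equal. The common length lies in $[p/3,2p]$, and each run differs from its set $V(I)$ by a $14\zeta p$-sparse set. As $14\zeta p\le\eta p/3$, (P2) applies.
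\end{proof}

\noindent\textbf{The cycle through the links.}
By~\eqref{eq:cost}, $N$ has $b\le h''/16$ inner links. By Corollary~\ref{cor:grow}, $H''$ has a good allocation with loads at most $1$ and with $2b$ taken vertices. Split these vertices into sets $X_1,X_2$ of size $b$. As $c$ is small, Claim~\ref{cl:connect} connects the heads of the inner links to $X_1$ through $R_1\setminus U$, and connects $X_2$ to their tails through $R_2\setminus U$. Each inner link $e$ now lies on its own path from some $u_e\in X_2$ to some $w_e\in X_1$. By~\eqref{eq:cost}, Lemma~\ref{lem:thread} applies in $H''$ to the pairs $(u_e,w_e)$, with classes given by the layers of $N$. Replace the edges of the resulting paths by their subdivisions in $D$. We obtain a cycle $Q$ within $U\cup R_1\cup R_2$ which traverses the inner links layer by layer. It avoids the set $S$ of heads of $S_0$ and the set $T$ of tails of $T_0$.

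\medskip\noindent\textbf{The remaining vertices.}
Let $W_0=V\setminus(V(Q)\cup S\cup T)$. It contains $V\setminus U^*$, which has at least $n/2$ vertices by (P4). Let $Y_1$ and $Y_2$ consist of the first $m$ and the last $m$ vertices of $W_0$. They are $2p$-sparse by Claim~\ref{cl:runs}, so $S\cup T\cup Y_1\cup Y_2$ is $O(c\eps^2)$-sparse. By Claim~\ref{cl:connect}, connect $S$ to $Y_1$ through $R_3\setminus(U\cup Y_2)$, and $Y_2$ to $T$ through $R_4\setminus(U\cup Y_1)$. Remove the interiors of these paths from $W_0$, and list the remaining set $W\supseteq V\setminus U^*$ in order as $w_1,\dots,w_z$. Its first and last $m$ vertices are still $Y_1$ and $Y_2$.

Split $\{1,\dots,z-m\}$ into sets of consecutive integers, each of size between $\lfloor m/2\rfloor$ and $m$. For each such set $J$, Claim~\ref{cl:runs} gives a perfect matching from $\{w_i:i\in J\}$ to $\{w_{i+m}:i\in J\}$. All the edges of these matchings go forwards in the list, so they form $m$ disjoint paths from $Y_1$ to $Y_2$ which cover $W$. With the connections just made, we have $m$ disjoint paths from $S$ to $T$ which cover $D-V(Q)$. By Lemma~\ref{lem:merge}, $D$ is Hamiltonian.
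\end{proof}

\section{Concluding remarks}
The criterion in Theorem~\ref{thm:local} is exact, and the factor $3/2$ in Theorem~\ref{thm:factor} is optimal. We have not optimised the constant $C$ in these results, and we do not know whether the factor $2$ for digraphs can be lowered to $3/2$.

We do not expect the dependence on $\eps$ in Theorem~\ref{thm:gap} to be optimal. M\"uyesser~\cite{Muy} asks whether $\lambda\le d-2$ already forces a Hamilton cycle. Our proof needs a gap of $d^{4/5+o(1)}$, and so leaves this question open, even with $2$ replaced by a large constant. Of the five factors of $1/\eps$ in our bound, two come from the two subdivisions, one from keeping the reserved vertices $O(\eps)$-sparse, and two from making the random sets regular up to a relative error $O(\eps)$. A constant gap would seem to need a different method.

\end{document}
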